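\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
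\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ogl}{\mathbf{O}_{\mathrm{gl}}}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\title{Galois Symmetries of Orbispaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Körschgen connected the orbit categories behind the two standard models of
orbispaces by a zig-zag of Dwyer-Kan equivalences. This paper shows that such a
comparison is far from unique, because unstable global homotopy theory has
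Galois symmetries. A dense subgroup of $\Gal(\overline{\Q}/\Qab)$ acts on the
global orbit category, without any localization or completion. This gives
continuum many inequivalent autoequivalences of the homotopy theory of
orbispaces. They fix every orbit, yet some of them change the homotopy type of a
finite orbispace. In contrast, the comparison is unique if all isotropy groups
have abelian identity component.

Our main tool applies beyond orbispaces. For the same group of Galois
automorphisms, we construct integral homotopy equivalences between simply
connected algebraic stacks with Tate motive and their conjugates, naturally in
the stack.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{orbispace} is a presheaf of spaces on the \emph{global orbit category}.
In the version $\Orb$ of Gepner and Henriques~\cite{GH}, the objects of this
category are the compact Lie groups, and the mapping spaces are the homotopy
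quotients
\[
  \Orb(H,G)=\Hom(H,G)\times_G EG
\]
by conjugation. Schwede~\cite{Sch} works with another orbit category $\Ogl$,
built from linear isometries. Körschgen~\cite{Ko} proved that the two are
Dwyer-Kan equivalent, and thereby linked stacks and topological groupoids to
orthogonal spaces. Further descriptions of unstable global homotopy theory have
been found since, see for instance~\cite{LNP,CCL}.

Once a theory has many models, one wants to know whether it matters how one
passes between them. For $(\infty,1)$-categories, Toën~\cite{To} showed that it
essentially does not: the only non-trivial autoequivalence is the passage to
opposite categories. For spaces there is no non-trivial autoequivalence at all,
and the same holds for orbispaces with finite isotropy. It is natural to expect
such a unicity theorem for compact Lie isotropy, too. We show that it fails, for
arithmetic reasons.

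A compact Lie group is the compact form of a reductive group, and homomorphisms
of reductive groups are defined over $\overline{\Q}$ up to conjugacy. Hence
Galois automorphisms permute the sets $\Rep(H,G)=\pi_0\Orb(H,G)$. It has been
known since Sullivan~\cite{Su74} that they also act on the profinite completions
of classifying spaces. The difficulty is to remove the completion, and to do so
coherently for all groups and all homomorphisms at once.

\subsection{Results}

Let $\Gamma:=\Gal(\overline{\Q}/\Qab)$ be the group of automorphisms of
$\overline{\Q}$ that fix all roots of unity. We regard $\Orb$ as an
$\infty$-category and write $\Pre(\Orb)$ for the $\infty$-category of
orbispaces. An orbispace is \emph{finite} if it is a finite colimit of
representables.

\begin{thm*}
There is a dense subgroup $\Sigma\subseteq\Gamma$ that acts on $\Orb$, and hence
on $\Pre(\Orb)$, through autoequivalences $\Phi_\sigma$ with the following
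properties.
\begin{enumerate}
\item[(i)] On $\Orb$, the functor $\Phi_\sigma$ is the identity on objects, and it
  acts on $\Rep(H,G)$ by Galois conjugation.
\item[(ii)] There are $2^{\aleph_0}$ pairwise inequivalent functors among the
  $\Phi_\sigma$.
\item[(iii)] There are $\sigma\in\Sigma$ and a finite orbispace $Y$ such that
  $\Phi_\sigma(Y)$ is not equivalent to $Y$.
\end{enumerate}
\end{thm*}

The three parts are Theorems~\ref{thm:action}, \ref{thm:continuum}
and~\ref{thm:moved}. Part (iii) says that no property expressible in terms of the
$\infty$-category $\Pre(\Orb)$ and its individual orbits characterizes the
homotopy type of $Y$.

\begin{cor*}
There are $2^{\aleph_0}$ zig-zags of Dwyer-Kan equivalences between $\Orb$ and
$\Ogl$ that induce pairwise inequivalent equivalences between the two homotopy
theories of orbispaces.
\end{cor*}

This is Corollary~\ref{cor:zigzags}. We do not determine the full group of
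autoequivalences, and we make no claim about global spectra.

The action is obtained from the next result, Theorem~\ref{thm:natural} below.
Here $\cX^\sigma$ is the base change of $\cX$ along $\sigma$, and $\cX(\C)$ is the
homotopy type of its complex points.

\begin{thm*}
Consider the stacks $\cX$ over $\overline{\Q}$ whose rational motive lies in the
localizing subcategory generated by the Tate motives, and all of whose conjugates
have simply connected complex points of finite type. For $\sigma\in\Sigma$, there
is a homotopy equivalence $\cX(\C)\simeq\cX^\sigma(\C)$ that is natural in $\cX$.
\end{thm*}

The proofs draw on several earlier ideas. We glue profinite and rational
information with Sullivan's arithmetic square~\cite{Su74}, and we describe
equivalences between realizations by an algebra, as Ayoub does~\cite{Ay23}. The
group $\Sigma$ consists of the elements of $\Gamma$ that act by rational matrices
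on all mixed Artin-Tate motives. Its prototype, for Kummer motives, is the
automorphism group of Zilber's cover of the multiplicative group~\cite{Zi}, and
our construction of its elements resembles his back-and-forth argument. The open
image theorem behind it is an adelic form of known $\ell$-adic density results,
see~\cite{HM}, and we prove it by the Kummer-theoretic method of Bashmakov and
Ribet~\cite{Ri}. Part (iii) uses a non-cyclotomic orthogonal discriminant of the
Janko group $J_1$, for which we rely on Craven~\cite{Cr} and on Nebe and
Parker~\cite{NP}.

\subsection{Organization of the Paper}

Section~\ref{sec:conj} defines $\Sigma$ and constructs the natural equivalences
$\cX(\C)\simeq\cX^\sigma(\C)$. In Section~\ref{sec:action}, we present $\Orb$ as
the complex points of a category enriched in algebraic stacks and deduce the
action. Section~\ref{sec:exotic} shows that the action is non-trivial, first by a
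computation with Gauss sums and then by exhibiting the orbispace $Y$.
Section~\ref{sec:general} treats global families and the monomorphism variant of
the orbit category.

The appendix contains the number theory needed to see that $\Sigma$ is large
(Theorem~\ref{thm:large}). It depends only on Subsection~\ref{subsec:motives}.

\section{Conjugate Homotopy Types}
\label{sec:conj}

\begin{convention}
Let $k:=\overline{\Q}\subseteq\C$, let $\A:=\Zh\otimes\Q$ be the ring of finite
adeles, and let $\chi$ be the cyclotomic character. We use the language of
$\infty$-categories~\cite{HTT,HA}. A \emph{stack} is an étale hypersheaf of spaces
on smooth $k$-varieties. A \emph{tensor functor} is a symmetric monoidal functor
that preserves colimits. We write $\Alg(-,-)$ for the space of maps of
$E_\infty$-algebras over $\Q$.
\end{convention}

The functor $X\mapsto X(\C)$ extends to a functor $\cX\mapsto\cX(\C)$ from stacks
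to spaces that preserves colimits and finite products. The profinite étale
homotopy type $\Pi\cX$ is defined without reference to $\C$. By the comparison
theorem, it is naturally equivalent to the profinite completion of $\cX(\C)$,
see~\cite{Ca}.

\subsection{A Reminder on Mixed Tate Motives}
\label{subsec:motives}

For a field $F\subseteq k$, let $\DM(F)$ be the $\infty$-category of motives over
$F$ with rational coefficients. Forming the motive is a tensor functor $M$ from
stacks to $\DM(k)$. We use the following standard facts.

\begin{enumerate}
\item[(M1)] \emph{Realizations.} Weil cohomology theories with coefficients in a
$\Q$-algebra $R$, viewed as presheaves of $E_\infty$-algebras, are equivalent to
tensor functors $\omega\colon\DM(k)\to D(R)$. The value of the theory on $X$ is
the dual of $\omega(MX)$, see~\cite[Section~1]{Ay23}. The theories
$C^*(X(\C);\Q)$ and $C^*(\Pi X;\Zh)\otimes\Q$ give the Betti and étale realizations
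\[
  b\colon\DM(k)\to D(\Q),\qquad e\colon\DM(k)\to D(\A),
\]
and the comparison theorem gives an equivalence $c\colon b\otimes\A\simeq e$ of
tensor functors. If a geometric motive is defined over $F$, then $\Gal(k/F)$ acts
continuously on the homology of its étale realization~\cite{Ay14,CD}.

\item[(M2)] \emph{Mixed Tate motives.} Let $F$ be a number field or $k$. The
iterated extensions of the objects $\Q(n)$ form a Tannakian category $\MT(F)$ with
fiber functor $b$. It is the heart of a bounded $t$-structure on the thick
subcategory generated by the $\Q(n)$. By Borel's theorem,
$\Hom(N,N'[i])=0$ for $N,N'\in\MT(F)$ and $i\geq2$. Hence every object of this
thick subcategory is a finite sum of shifts of mixed Tate motives.
See~\cite{Le} and~\cite[Section~1]{DG}; the case $F=k$ follows by passing to the
colimit.

\item[(M3)] \emph{Extensions.} For a number field $F$ and $n\geq1$, let
$E_n:=H^1(F,\Z(n))$ be the motivic cohomology group. Then
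$E_n\otimes\Q=\Ext^1_{\MT(F)}(\Q,\Q(n))$. Modulo torsion, $E_n$ is free abelian:
we have $E_1=F^\times$, and for $n\geq2$ the quotient is finitely generated, as is
$K_{2n-1}(F)$. The cycle maps $E_n/m\to H^1_{\text{\'et}}(F,\Z/m(n))$ are injective
by the norm residue theorem. See~\cite[Chapter~VI]{We}. Their limit, tensored
with $\Q$, sends an extension to the class of its étale
realization~\cite{Ay14,CD}.

\item[(M4)] \emph{Mixed Artin-Tate motives.} A motive over $\Q$ is \emph{mixed
Artin-Tate} if it becomes mixed Tate over some number field. These motives form a
Tannakian category with countably many isomorphism classes,
see~\cite[Section~2]{DG}. For such a motive $N$, let $\cG_N$ be the Tannakian
group, with respect to $b$, of the subcategory generated by $N$ and $\Q(1)$. The
weight filtration gives an extension
\[
  1\to U_N\to\cG_N\to\Gm\times\Gal(F_N/\Q)\to1 ,
\]
where $U_N$ is unipotent and $F_N$ is the splitting field of the Artin motives
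occurring in $N$. The identity component $U_N\rtimes\Gm$ is the Tannakian group of
the subcategory of $\MT(F_N)$ generated by $N$ and $\Q(1)$. The Galois action on
$e\simeq b\otimes\A$ is a continuous homomorphism
\[
  \rho_N\colon\Gal(k/\Q)\to\cG_N(\A)
\]
that lifts $\sigma\mapsto(\chi(\sigma),\sigma|_{F_N})$.
\end{enumerate}

\begin{definition}
Let $\Sigma$ be the group of all $\sigma\in\Gamma$ such that
$\rho_N(\sigma)\in\cG_N(\Q)$ for every mixed Artin-Tate motive $N$.
\end{definition}

It is not obvious that $\Sigma$ is non-trivial. The following will be proven in
the appendix.

\begin{thm}
\label{thm:large}
The group $\Sigma$ is dense in $\Gamma$. If $L/\Qab$ is a Galois extension whose
group is not topologically finitely generated, then the image of $\Sigma$ in
$\Gal(L/\Qab)$ has cardinality $2^{\aleph_0}$.
\end{thm}

\subsection{Rational Structures}

Let $\cT\subseteq\DM(k)$ be the localizing subcategory generated by the compact,
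invertible objects $\Q(n)$, $n\in\Z$. It is closed under tensor products.

\begin{definition}
A \emph{rational structure} is a tensor functor $\omega\colon\cT\to D(\Q)$
together with an equivalence of tensor functors
$\omega\otimes\A\simeq e|_{\cT}$.
\end{definition}

The pair $(b,c)$ is a rational structure. For $\sigma\in\Gal(k/\Q)$, the varieties
$X$ and $X^\sigma$ are isomorphic as schemes, so there are natural equivalences
$\Pi(\cX^\sigma)\simeq\Pi\cX$ and $e(N^\sigma)\simeq e(N)$. Thus we obtain a second
rational structure $(b_\sigma,c_\sigma)$ with $b_\sigma(N):=b(N^\sigma)$.

\begin{prop}
\label{prop:structures}
For $\sigma\in\Sigma$, the space of equivalences of rational structures
$(b_\sigma,c_\sigma)\simeq(b,c)$ is contractible.
\end{prop}

\begin{proof}
Let $b_*\colon D(\Q)\to\cT$ be right adjoint to $b$, and consider the commutative
algebra $\mathcal{B}:=b_*\Q$. The functor $b_*$ preserves colimits because $b$
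preserves compact objects. It is conservative because $\Q$ lies in the image of
$b$. It satisfies the projection formula because $\cT$ is generated by invertible
objects. Therefore $b$ identifies $D(\Q)$ with the category of
$\mathcal{B}$-modules in $\cT$, see~\cite[Proposition~5.29]{MNN}.

Let $R$ be $\Q$ or $\A$. By the universal property of module
categories~\cite[Section~4.8.5]{HA}, factorizations of the tensor functor
$b_\sigma\otimes R$ through $b$ correspond to algebra maps from
$P:=b_\sigma(\mathcal{B})$ to $R$. The space of tensor functors $D(\Q)\to D(R)$ is
contractible. So the space of equivalences $b_\sigma\otimes R\simeq b\otimes R$
is $\Alg(P,R)$. An equivalence corresponds to its composite
$P\to b(\mathcal{B})\otimes R\to R$ with the counit.

We claim that $P$ is concentrated in degree $0$. The object $\mathcal{B}$ is a
filtered colimit of compact objects. By (M2), every element of $\pi_iP$ is
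therefore in the image of $b_\sigma(f)$ for some $f\colon N[i]\to\mathcal{B}$ with
$N\in\MT(k)$. This map is adjoint to a map $b(N)[i]\to\Q$, which vanishes for
$i\neq0$. The claim follows.

Consequently, $\Alg(P,\Q)\to\Alg(P,\A)$ is an injection of sets. The space in
question is its fiber over the homomorphism $\varphi\colon P\to\A$ that
corresponds to $c^{-1}c_\sigma$. It remains to see that $\varphi$ has rational
values.

If $N$ is the base change of a mixed Artin-Tate motive, then $N^\sigma=N$, and
$c^{-1}c_\sigma$ is the action of $\sigma^{\pm1}$ on $b(N)\otimes\A$, the sign
depending on conventions. As $\sigma\in\Sigma$, it maps $b_\sigma(N)$ into $b(N)$.
Every object of $\MT(k)$ descends to a number field, and so it is a summand of the
base change of its pushforward to $\Q$. Passing to summands, shifts and filtered
colimits, we find that $c^{-1}c_\sigma$ maps $\pi_*b_\sigma(N)$ into $\pi_*b(N)$ for
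all $N\in\cT$. The case $N=\mathcal{B}$ gives $\varphi(P)\subseteq\Q$.
\end{proof}

\subsection{The Natural Equivalence}

We now recover an integral homotopy type from a rational structure. Let $Y$ be a
simply connected space of finite type, and let $\widehat{Y}$ be the space of points
of its profinite completion. Evaluation at such a point is an algebra map
$C^*(Y;\Zh)\otimes\Q\to\A$. Since $Y$ has finite type, its source is $C^*(Y;\A)$.
This defines the lower map in the following form of Sullivan's arithmetic square.

\begin{lemma}
\label{lem:square}
The natural square
\[
\begin{tikzcd}
  Y \rar \dar & \Alg(C^*(Y;\Q),\Q) \dar \\
  \widehat{Y} \rar & \Alg(C^*(Y;\Q),\A)
\end{tikzcd}
\]
is cartesian.
\end{lemma}

\begin{proof}
All four spaces are simply connected. We have
$\pi_n\widehat{Y}=\pi_nY\otimes\Zh$ by~\cite{Su74}. The minimal model of $Y$ shows
that $\pi_n\Alg(C^*(Y;\Q),R)=\pi_nY\otimes R$ for a $\Q$-algebra $R$,
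see~\cite{Su77}. On $\pi_n$, the maps are induced by the ring maps between
$\Z$, $\Zh$, $\Q$ and $\A$. Indeed, by naturality it suffices to check this for
$Y=S^n$, where it can be read off in $H^n$. The lemma now follows from the exact
sequences
\[
  0\to\pi_nY\to\pi_nY\otimes(\Zh\oplus\Q)\to\pi_nY\otimes\A\to0. \qedhere
\]
\end{proof}

\begin{definition}
Let $\cC$ be the full subcategory of those stacks $\cX$ such that $M\cX\in\cT$ and
such that $\cX^\tau(\C)$ is simply connected and of finite type for every
$\tau\in\Gal(k/\Q)$.
\end{definition}

\begin{thm}
\label{thm:natural}
For $\sigma\in\Sigma$, there is an equivalence $\cX(\C)\simeq\cX^\sigma(\C)$ that is
natural in $\cX\in\cC$. These equivalences define an action of $\Sigma$ on the pair
formed by $\cC$ and the functor $\cX\mapsto\cX(\C)$.
\end{thm}

\begin{proof}
For a stack $\cX$, let $C_e(\cX)$ be the $\A$-linear dual of $e(M\cX)$. It is a
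commutative algebra via the diagonal of $\cX$. The functor $C_e$ turns colimits
into limits, so it is right Kan extended from smooth varieties. By (M1), there is
thus a natural map of algebras
\begin{equation}
\label{eq:cochains}
  C^*(\Pi\cX;\Zh)\otimes\Q\to C_e(\cX).
\end{equation}
The comparison theorem identifies it with
$C^*(\cX(\C);\Zh)\otimes\Q\to C^*(\cX(\C);\A)$. Hence it is an equivalence for
$\cX\in\cC$.

Now let $\omega$ be a rational structure and $\cX\in\cC$. Let $C_\omega(\cX)$ be the
dual of $\omega(M\cX)$. The given equivalence $\omega\otimes\A\simeq e|_{\cT}$ yields
an algebra map $C_\omega(\cX)\to C_e(\cX)$. Composing it with the inverse
of~\eqref{eq:cochains} and evaluating at points of $\Pi\cX$, we can form the
pullback
\[
  B_\omega(\cX):=\Map(\ast,\Pi\cX)\times_{\Alg(C_\omega(\cX),\A)}\Alg(C_\omega(\cX),\Q).
\]
For $\omega=(b,c)$, this is the pullback of Lemma~\ref{lem:square} for $Y=\cX(\C)$.
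For $\omega=(b_\sigma,c_\sigma)$, it is the one for $Y=\cX^\sigma(\C)$, by the
definition of $c_\sigma$. Proposition~\ref{prop:structures} now gives natural
equivalences
\[
  \cX(\C)\simeq B_b(\cX)\simeq B_{b_\sigma}(\cX)\simeq\cX^\sigma(\C).
\]

Finally, the pair $(\cC,B_\omega)$ depends only on the abstract field $k$ and on the
rational structure, and it is functorial for isomorphisms of these data. By
Proposition~\ref{prop:structures}, the automorphisms of $(k,b,c)$ that lie over
elements of $\Sigma$ form the discrete group $\Sigma$. This gives the action.
\end{proof}

\section{The Galois Action on the Orbit Category}
\label{sec:action}

\subsection{An Algebraic Model of the Orbit Category}

Reductive groups need not be connected in what follows.

\begin{lemma}
The complexification of a compact Lie group has a model over $\Qab$.
\end{lemma}

\begin{proof}
Let $\bG$ be a complex reductive group, and let $\mathbf{Z}$ be the center of
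$\bG^0$. The stabilizer in $\bG$ of a pinning of $\bG^0$ meets every component of
$\bG$, and it meets $\bG^0$ in $\mathbf{Z}$. By~\cite[Lemme~5.11]{BS}, this
stabilizer has a finite subgroup $E$ that meets all of its components. Thus
$\bG=(\bG^0\rtimes E)/(E\cap\mathbf{Z})$. In the split model of $\bG^0$, pinned
automorphisms are defined over $\Q$, and torsion points of $\mathbf{Z}$ are
defined over $\Qab$.
\end{proof}

For each object $G$ of $\Orb$, we fix such a model and denote its base change to
$k$ by $\bG$. We use constant group schemes for finite groups, and the standard
models $\SL_n$ and $\SO_n$ for $\SU(n)$ and $\SO(n)$. Here $\SO_n$ refers to the sum
of $n$ squares.

By~\cite[Theorem~2]{Br}, the homomorphisms $\bH\to\bG$ form a smooth scheme in
which every conjugation orbit is open. The quotient stack is therefore
\[
  \cO(H,G):=[\Hom(\bH,\bG)/\bG]\simeq\coprod_{[\alpha]}B\mathbf{C}(\alpha),
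\]
where $\mathbf{C}(\alpha)$ is the centralizer of $\alpha$, again a reductive group.
The composition in $\Orb$ comes from the functors between action groupoids given by
\[
  (\beta,g),(\alpha,h)\mapsto(\beta\alpha,\beta(h)g),
\]
see~\cite[Subsection~3.1]{Ko}. The same formula turns $\cO$ into a category
enriched in stacks. It is defined over $\Qab$, so it comes with compatible
isomorphisms $\cO^\sigma\cong\cO$ for $\sigma\in\Gamma$.

Applying $\cX\mapsto\cX(\C)$ to the mapping stacks gives an $\infty$-category
$\cO(\C)$. Its mapping spaces are the homotopy quotients of $\Hom(\bH,\bG)(\C)$ by
$\bG(\C)$.

\begin{lemma}
Complexification defines an equivalence $\Orb\to\cO(\C)$.
\end{lemma}

\begin{proof}
Complexification is compatible with the composition formula. It is a standard
consequence of the polar decomposition that it is bijective on conjugacy classes
of homomorphisms, and that the centralizer of $\alpha\colon H\to G$ is a maximal
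compact subgroup of the centralizer of its complexification. Each component of a
mapping space is the classifying space of the respective centralizer, so the
functor is an equivalence on mapping spaces.
\end{proof}

We identify $\Orb$ with $\cO(\C)$ from now on. Taking groupoids of $k$-points
instead, we obtain a $(2,1)$-category $\cO(k)$. Its morphisms are the homomorphisms
$\bH\to\bG$, and its $2$-morphisms are the conjugating elements of $\bG(k)$. There
is an evident functor
\[
  j\colon\cO(k)\to\Orb,
\]
which is bijective on objects and on components of mapping spaces. An element
$\sigma\in\Gamma$ acts on $\cO(k)$ by the functor $\sigma_*$ that applies $\sigma$ to
the coefficients of homomorphisms and of conjugating elements.

\subsection{Construction of the Action}

Let $\cR$ be the full subcategory of stacks spanned by the coproducts of
classifying stacks of reductive groups. It is closed under finite products and
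contains the stacks $\cO(H,G)$. Let $\cR^0\subseteq\cR$ consist of the $B\bG$ with
$\bG$ connected.

\begin{lemma}
\label{lem:kan}
We have $\cR^0\subseteq\cC$, and the functor $\cX\mapsto\cX(\C)$ on $\cR$ is the left
Kan extension of its restriction to $\cR^0$.
\end{lemma}

\begin{proof}
Let $\bG$ be connected. Its Bruhat cells are products of affine spaces and split
tori, so $M\bG\in\cT$ by the Gysin sequence. The motive of $B\bG$ is the colimit of
a simplicial object with terms $(M\bG)^{\otimes n}$, so it lies in $\cT$, too. The
classifying space of a connected Lie group is simply connected and of finite
type. Hence $\cR^0\subseteq\cC$.

A map from an object of $\cR^0$ to a coproduct factors through a unique summand.
It therefore suffices to compute the Kan extension at $B\bG$, where $\bG$ is now
arbitrary. The map $q\colon B\bG^0\to B\bG$ is a torsor under the finite group
$\pi:=\pi_0\bG$, and it spans a full subcategory $B\pi$ of the slice
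$\cR^0_{/B\bG}$. For any object $B\bH\to B\bG$ of the slice, the pullback of $q$ is
trivial because $\bH$ is connected. So the maps from this object to $q$ form a free
transitive $\pi$-set. By~\cite[Theorem~4.1.3.1]{HTT}, $B\pi$ is cofinal. The value
of the Kan extension is thus $(B\bG^0)(\C)_{h\pi}\simeq(B\bG)(\C)$.
\end{proof}

\begin{thm}
\label{thm:action}
The group $\Sigma$ acts on $\Orb$ through autoequivalences $\Phi_\sigma$ that are
the identity on objects and satisfy $\Phi_\sigma\circ j\simeq j\circ\sigma_*$.
\end{thm}

\begin{proof}
Base change along $\sigma$ is an autoequivalence of $\cR$ that preserves $\cR^0$.
By Lemma~\ref{lem:kan}, the equivalences $\cX(\C)\simeq\cX^\sigma(\C)$ of
Theorem~\ref{thm:natural} extend uniquely from $\cR^0$ to $\cR$, along with their
coherences. Both functors preserve finite products, so these equivalences are
automatically monoidal for the cartesian structures. Change of enrichment is
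functorial in monoidal functors and monoidal transformations~\cite{GHa}. We obtain
an action of $\Sigma$ on $\cO(\C)$, given on mapping spaces by
\[
  \cO(H,G)(\C)\simeq\cO(H,G)^\sigma(\C)\simeq\cO(H,G)(\C).
\]

The functor $j$ is induced by the natural map $\cX(k)\to\cX(\C)$. Since
$\cX\mapsto\cX(k)$ is corepresented by the terminal object of $\cR$, there is a
contractible space of natural maps from it to $\cX\mapsto\cX^\sigma(\C)$. Hence the
composites
\[
  \cX(k)\to\cX(\C)\simeq\cX^\sigma(\C)
  \quad\text{and}\quad
  \cX(k)\xrightarrow{\ \sigma\ }\cX^\sigma(k)\to\cX^\sigma(\C)
\]
agree. Changing the enrichment gives $\Phi_\sigma j\simeq j\sigma_*$.
\end{proof}

The induced autoequivalence of $\Pre(\Orb)$ is also denoted by $\Phi_\sigma$.

\begin{rem}
Theorem~\ref{thm:action} fails for the whole group $\Gamma$. Suppose that
$\Phi j\simeq j\sigma_*$ for some autoequivalence $\Phi$. On maps from the trivial
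group to $U(1)$, the functor $j$ is $Bk^\times\to K(\Z,2)$. Its fiber is the
classifying space of the discrete $\Q$-vector space
$\{z\in\C: e^{2\pi iz}\in k\}$. So $\sigma$ lifts to a linear automorphism of this
vector space. It follows that there is an integer $m$ with
$\sigma(2^{1/n})=e^{2\pi im/n}2^{1/n}$ for all $n$. But as $\sigma$ ranges over
$\Gamma$, the exponent $m$ ranges over an open subgroup of $\Zh$.
\end{rem}

\section{Exotic Autoequivalences}
\label{sec:exotic}

\subsection{Roots of Gauss Sums}

Elements of $\Gamma$ fix all characters of finite groups. However, rescaling an
intertwining operator to have determinant $1$ requires extracting a root, and this
root need not be cyclotomic. The next lemma shows that $\Orb$ detects it.

\begin{lemma}
\label{lem:detect}
Let $K\subseteq\Qab$ be a number field, $n\geq3$, and $A\in\GL_n(K)$. Let
$S\subseteq W\subseteq\SL_n(K)$ be finite groups such that $S$ is absolutely
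irreducible and $A^{-1}SA\subseteq W$. Choose $\lambda\in k$ with
$\lambda^n\det A=1$. If $\sigma\in\Gamma$ satisfies $j\sigma_*\simeq j$, then
$\sigma(\lambda)/\lambda\in K$.
\end{lemma}

\begin{proof}
Let $i\colon S\to W$ and $a\colon W\to\SL_n$ be the inclusions, and define
$i'\colon S\to W$ by $i'(s):=A^{-1}sA$. These three morphisms are fixed by
$\sigma_*$. By Schur's lemma, the $2$-morphisms from $ai$ to $ai'$ are the matrices
$t\in\mu_n\cdot\lambda A$.

Irreducible homomorphisms to $\SL_n$ have finite centralizers, and so do all
homomorphisms to finite groups. The corresponding components of mapping spaces in
$\Orb$ are therefore groupoids, whose morphisms are the conjugating elements. A
natural equivalence $j\simeq j\sigma_*$ thus provides automorphisms
$\theta_S,\theta_W,\theta$ of $S$, $W$ and $\SL_n(\C)$, together with conjugating
elements that fill the naturality squares of $a$, $i$ and $i'$.

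After changing $\theta$ by an inner automorphism, we may assume that the element
for $a$ is trivial. Then $\theta|_W=\theta_W$. The elements for $i$ and $i'$ are
$w,w'\in W$ with
\[
  \theta(s)=w\,\theta_S(s)\,w^{-1},\qquad
  \theta(i'(s))=w'\,i'(\theta_S(s))\,w'^{-1}.
\]
The same elements fill the squares of $ai$ and $ai'$. Naturality with respect to
the $2$-morphism $t$ now reads
\begin{equation}
\label{eq:natural}
  \theta(t)=w\,\sigma(t)\,w'^{-1}\qquad\text{for all }t\in\mu_n\cdot\lambda A.
\end{equation}

Comparing~\eqref{eq:natural} for $t$ and $zt$, we get $\theta(z)=\sigma(z)=z$ for
$z\in\mu_n$. The outer automorphisms of $\SL_n$ invert the center, and $n\geq3$.
Hence $\theta$ is conjugation by a matrix $u$. This matrix intertwines the
absolutely irreducible $K$-representations $a$ and $a\theta_W$, so it can be
rescaled to lie in $\GL_n(K)$. For $t=\lambda A$, equation~\eqref{eq:natural} becomes
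$\lambda\cdot uAu^{-1}=\sigma(\lambda)\cdot wAw'^{-1}$. Both matrices have entries in
$K$, and the claim follows.
\end{proof}

We apply this to the principal series of $\SL_2(\F_p)$. Let $p\geq5$ be a prime,
and set $n:=p+1$ and $K:=\Q(\mu_{p-1})$. Let $W\subseteq\SL_n(K)$ be the group of
monomial matrices of determinant $1$ whose non-zero entries lie in $\mu_{p-1}$.
Choose an injective character $\eta\colon\F_p^\times\to K^\times$, put $\eta(0):=0$,
and let
\[
  V_\eta:=\{f\colon\F_p^2\setminus\{0\}\to K\ :\ f(xv)=\eta(x)f(v)
  \text{ for all }x\in\F_p^\times\}.
\]
This representation of $\SL_2(\F_p)$ is absolutely irreducible because
$\eta^2\neq1$. We identify $V_\eta$ and $V_{\eta^{-1}}$ with $K^n$ by evaluating at
the vectors $(x,1)$, $x\in\F_p$, and $\infty:=(1,0)$. As $\SL_2(\F_p)$ is perfect,
it acts on both through $W$. Let $S\subseteq W$ be its image on $V_\eta$. The usual
intertwining operator is
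\[
  A_p\colon V_{\eta^{-1}}\to V_\eta,\qquad
  (A_pf)(v):=\sum_{v'}\eta(\det(v,v'))f(v'),
\]
where $v'$ runs through the $n$ chosen vectors.

\begin{lemma}
\label{lem:gauss}
Up to a root of unity, $\det A_p$ equals $p\,g^{p-1}$, where
$g:=\sum_{x\in\F_p}\eta(x)e^{2\pi ix/p}$.
\end{lemma}

\begin{proof}
We have $(A_pf)(x)=\sum_y\eta(x-y)f(y)+\eta(-1)f(\infty)$ and
$(A_pf)(\infty)=\sum_yf(y)$, with sums over $y\in\F_p$. Each of the $p-1$
non-trivial additive characters $\psi$ of $\F_p$, extended by zero to $\infty$, is
an eigenvector. Its eigenvalue $\sum_x\eta(x)\psi(-x)$ is $g$ times a root of
unity. On the span of the characteristic functions of $\F_p$ and of $\infty$, the
determinant is $-\eta(-1)p$.
\end{proof}

In particular, $A_p$ is invertible and $A_p^{-1}SA_p\subseteq W$. Choose $\lambda_p$
with $\lambda_p^{p+1}\det A_p=1$. Let $d_p$ be the odd part of $p+1$, and set
\[
  r_p:=\lambda_p^{(p+1)/d_p},\qquad L:=\Qab(r_p:p\geq5).
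\]

\begin{lemma}
\label{lem:kummer}
We have $\Gal(L/\Qab)\cong\prod_{p\geq5}\mu_{d_p}$.
\end{lemma}

\begin{proof}
The element $r_p^{d_p}=(\det A_p)^{-1}$ lies in $\Qab$. By Kummer theory, we have to
show that a finite product $\prod_qr_q^{a_q}$ lies in $\Qab$ only if $d_p$ divides
$a_p$ for all $p$.

By Stickelberger's theorem~\cite[Section~6.2]{Wa}, there is a $p$-adic valuation
$v$ on $k$ with $v(p)=p-1$ and $v(g)=1$. Its value group on $\Qab$ is $\Z[1/p]$.
For $q\neq p$, we have $v(r_q)=0$ because the Gauss sums of $\F_q$ divide $q$. By
Lemma~\ref{lem:gauss}, the product has valuation $-2(p-1)a_p/d_p$. Since $d_p$ is
coprime to $2p(p-1)$, this lies in $\Z[1/p]$ only if $d_p$ divides $a_p$.
\end{proof}

\begin{thm}
\label{thm:continuum}
If $\sigma,\tau\in\Sigma$ and $\Phi_\sigma\simeq\Phi_\tau$, then $\sigma$ and $\tau$
agree on $L$. The $\Phi_\sigma$ represent $2^{\aleph_0}$ equivalence classes of
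autoequivalences, both of $\Orb$ and of $\Pre(\Orb)$.
\end{thm}

\begin{proof}
An equivalence between the functors on $\Pre(\Orb)$ restricts to one on $\Orb$ by
the Yoneda lemma, so it suffices to consider $\Orb$. Theorem~\ref{thm:action} gives
$j\sigma_*\simeq j\tau_*$, and hence $j\gamma_*\simeq j$ for
$\gamma:=\sigma\tau^{-1}$. By Lemma~\ref{lem:detect},
\[
  \gamma(\lambda_p)/\lambda_p\in\mu_{p+1}\cap\Q(\mu_{p-1})=\{\pm1\}.
\]
As $(p+1)/d_p$ is even, $\gamma$ fixes $r_p$. This proves the first assertion.

There are infinitely many primes $p\equiv2\pmod3$, so $3$ divides infinitely many
$d_p$. By Lemma~\ref{lem:kummer}, the group $\Gal(L/\Qab)$ is not topologically
finitely generated. The second assertion follows from Theorem~\ref{thm:large}.
\end{proof}

\begin{cor}
\label{cor:zigzags}
There are $2^{\aleph_0}$ zig-zags of Dwyer-Kan equivalences between $\Orb$ and $\Ogl$
that induce pairwise inequivalent functors $\Pre(\Orb)\to\Pre(\Ogl)$.
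\end{cor}

\begin{proof}
Compose the equivalence of~\cite{Ko} with the $\Phi_\sigma$. Since topological
categories model $\infty$-categories~\cite{HTT}, each composite is represented by a
zig-zag of Dwyer-Kan equivalences.
\end{proof}

\subsection{An Orbispace that Differs from its Conjugate}

Let $J$ be the first Janko group. It is simple and has no outer automorphisms. It
has an absolutely irreducible orthogonal representation $\rho$ of dimension $56$,
which we realize over $\Qab$. Let $Q$ be the Gram matrix of a non-zero invariant
form over $\Qab$. Then $\delta:=\det Q$ is well-defined up to squares. We use that
\[
  \sqrt{\delta}\notin\Qab.
\]
Indeed, when $\delta$ is computed over the character field $\Q(\sqrt5)$, its square
root generates an extension of $\Q$ that is not Galois, see~\cite{Cr}
and~\cite{NP}. By density, there is $\sigma\in\Sigma$ with
$\sigma(\sqrt\delta)=-\sqrt\delta$.

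Choose $T\in\GL_{56}(k)$ with $T^tQT=1$, and let
$\alpha:=T^{-1}\rho T\colon J\to\SO_{56}$. Then $\alpha':=\sigma_*\alpha$ is the
conjugate of $\alpha$ by $T^{-1}\sigma(T)$, an orthogonal matrix of determinant $-1$.
The centralizer of $\alpha$ in $\mathrm{O}_{56}$ is $\{\pm1\}$, which lies in
$\SO_{56}$. Therefore
\begin{equation}
\label{eq:moved}
  [\alpha]\neq[\alpha']\quad\text{in }\Rep(J,\SO(56)).
\end{equation}
An outer automorphism of $\SO(56)$ also exchanges these classes, and we rule it out
with a second homomorphism. Let $\beta\colon S_3\to\SO_{56}$ be the sum of $28$ copies
of the plane reflection representation. Its entries lie in $\Q(\sqrt3)$, so it is
fixed by $\sigma_*$. Its centralizer in $\mathrm{O}_{56}$ is $1\otimes\mathrm{O}_{28}$,
which lies in $\SO_{56}$. Hence an automorphism of $\SO(56)$ that fixes $[\beta]$ is
inner.

Set $G_0:=\SO(56)$, $G_1:=J\times\Z/2$ and $G_2:=S_3\times\Z/5$. Write $\mathbb{B}G$
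for the orbispace represented by $G$, and let $Y$ be the colimit of
\[
  \mathbb{B}G_1\longleftarrow\mathbb{B}J\xrightarrow{\ \alpha\ }\mathbb{B}G_0
  \xleftarrow{\ \beta\ }\mathbb{B}S_3\longrightarrow\mathbb{B}G_2 ,
\]
where the outer maps are the inclusions.

\begin{thm}
\label{thm:moved}
The finite orbispaces $Y$ and $\Phi_\sigma(Y)$ are not equivalent.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:action}, $Y':=\Phi_\sigma(Y)$ is the same colimit with $\alpha'$ in
place of $\alpha$. The set $\pi_0Y(H)$ is the colimit of the corresponding diagram of
sets $\Rep(H,-)$, and likewise for $Y'$. Let $y_m\in\pi_0Y(G_m)$ and
$y'_m\in\pi_0Y'(G_m)$ be the classes of the identity, for $m=0,1,2$. The identity of
$G_m$ does not factor through $J$ or $S_3$, so it is the only representative of its
class. Moreover, the outer maps of the diagram have retractions, so
$\Rep(H,G_0)\to\pi_0Y'(H)$ is injective.

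Suppose that $f\colon Y\to Y'$ is an equivalence. Write $f(y_m)=\varphi^*y'_l$ and
$f^{-1}(y'_l)=\psi^*y_q$ for homomorphisms $\varphi\colon G_m\to G_l$ and
$\psi\colon G_l\to G_q$. Then $y_m=(\psi\varphi)^*y_q$, so $q=m$ and $\psi\varphi$ is
inner. None of the three groups is a retract of another one. Hence
$f(y_m)=\theta_m^*y'_m$ for an automorphism $\theta_m$ of $G_m$.

The subgroups $J\subseteq G_1$ and $S_3\subseteq G_2$ are characteristic and have only
inner automorphisms. Applying $f$ to the relation $\alpha^*y_0=y_1|_J$ therefore
gives
\[
  (\theta_0\alpha)^*y'_0=y'_1|_J=\alpha'^*y'_0 .
\]
Thus $[\theta_0\alpha]=[\alpha']$. In the same way, $[\theta_0\beta]=[\beta]$. The
second equation shows that $\theta_0$ is inner, and then the first one
contradicts~\eqref{eq:moved}.
\end{proof}

\section{Variants of the Main Results}
\label{sec:general}

\subsection{Global Families}

For a global family $\cF$, let $\Orb^\cF\subseteq\Orb$ be the full subcategory on
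the groups in $\cF$. The $\Phi_\sigma$ are the identity on objects, so they restrict
to $\Orb^\cF$. Whether unicity holds depends on the family.

\begin{prop}\leavevmode
\begin{enumerate}
\item[(i)] If all groups in $\cF$ have abelian identity component, then the spaces
of autoequivalences of $\Orb^\cF$ and of $\Pre(\Orb^\cF)$ are contractible.
\item[(ii)] If $\cF$ contains $\SU(6)$, then these spaces are not connected.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Rezk's theorem~\cite{Re}, the map $\Orb(H,G)\to\Map(BH,BG)$ is an
equivalence when $G$ has abelian identity component. So the functor
$B=\Orb^\cF(1,-)$ to spaces is fully faithful. It follows that the space of
autoequivalences $\Phi$ equipped with an equivalence $B\Phi\simeq B$ is contractible.
For a given $\Phi$, such equivalences correspond, by the Yoneda lemma, to
equivalences between the terminal objects $1$ and $\Phi^{-1}(1)$. These also form a
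contractible space, which proves the claim for $\Orb^\cF$. The same argument applies
to its idempotent completion, whose autoequivalences are those of the presheaf
category.

(ii) For $p=5$, the proof of Lemma~\ref{lem:detect} involves only $\SU(6)$ and two
of its finite subgroups. Since $d_5=3$, density and Lemma~\ref{lem:kummer} provide
$\sigma\in\Sigma$ with $\sigma(r_5)\neq r_5$. As in Theorem~\ref{thm:continuum}, the
restriction of $\Phi_\sigma$ is not equivalent to the identity.
\end{proof}

\subsection{Injective Homomorphisms}

Let $\Orb^{\mathrm{mono}}\subseteq\Orb$ be the subcategory given by the components of
the injective homomorphisms, as in~\cite{GH,Ko}.

\begin{cor}
The action of $\Sigma$ restricts to $\Orb^{\mathrm{mono}}$. It yields $2^{\aleph_0}$
pairwise inequivalent autoequivalences of $\Orb^{\mathrm{mono}}$ and of
$\Pre(\Orb^{\mathrm{mono}})$.
\end{cor}

\begin{proof}
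Galois conjugation preserves injectivity, and the proof of Lemma~\ref{lem:detect}
uses injective homomorphisms only. So the proof of Theorem~\ref{thm:continuum}
applies.
\end{proof}

\appendix

\section{Rational Points in Galois Images}

This appendix proves Theorem~\ref{thm:large}. We first show that Galois images are
open in the adelic points of the groups $U_N$. This allows us to correct a Galois
automorphism on one motive after another.

\subsection{An Open Image Theorem}

\begin{lemma}
\label{lem:nilpotent}
Let $U$ be a unipotent group over $\Q$, and let $I\subseteq U(\A)$ be a compact
subgroup. Then $I$ is topologically finitely generated. If its image in
$U^{\mathrm{ab}}(\A)$ is open, then $I$ is open.
\end{lemma}

\begin{proof}
We use induction on the nilpotency class $s$. A compact subgroup of $\A^r$ is
topologically generated by $r$ elements, which settles the abelian case. Let $Z$ be
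the last non-trivial term of the lower central series. Then $I$ is an extension of
its image in $(U/Z)(\A)$ by $I\cap Z(\A)$, and the first claim follows.

Now assume that the image of $I$ in $U^{\mathrm{ab}}(\A)$ is open. Then it contains a
lattice of $U^{\mathrm{ab}}(\Q)$. The iterated commutator is a multilinear map
$(U^{\mathrm{ab}})^s\to Z$ whose values span $Z$. Hence the closed subgroup
$I\cap Z(\A)$ contains a lattice of $Z(\Q)$, so it is open in $Z(\A)$. By induction,
the image of $I$ in $(U/Z)(\A)$ is open. Let $I_0\subseteq U(\A)$ be a compact open
subgroup. The intersection $I\cap I_0$ has finite index in $I$, so it inherits these
two properties. It therefore has finite index in $I_0$. Being closed, it is open.
\end{proof}

\begin{prop}
\label{prop:open}
For every mixed Artin-Tate motive $N$, the group $\rho_N(\Gal(k/F_N\Qab))$ is open in
$U_N(\A)$.
\end{prop}

\begin{proof}
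We drop the index $N$ and set $\Gamma':=\Gal(k/F\Qab)$. Decompose
$U^{\mathrm{ab}}=V_1\oplus\dots\oplus V_h$ such that $\Gm$ acts on $V_n$ as it does on
$\Q(n)$. By Lemma~\ref{lem:nilpotent}, it suffices to show that the image $I$ of
$\Gamma'$ in $U^{\mathrm{ab}}(\A)$ is open.

The image of $\Gal(k/F)$ under $\chi$ is open in $\Zh^\times$. So there is
$\gamma\in\Gal(k/F)$ such that $u:=\chi(\gamma)$ has infinite order in every
$\Z_\ell^\times$ and is a primitive root modulo almost all primes $\ell$. Hence there
is an integer $w\geq1$ that is divisible in $\Zh$ by $u^n-1$ for all $1\leq n\leq h$.

We first show that the projection of $I$ to $V_n(\A)$ is open. A linear form $\xi$ on
$V_n$ defines a two-dimensional representation of $U\rtimes\Gm$. By (M4), this is an
extension of $\Q$ by $\Q(n)$ in $\MT(F)$, and it splits only for $\xi=0$. We obtain a
linear injection $V_n^\vee\to E_n\otimes\Q$. Choose a basis $\xi_1,\dots,\xi_r$ whose
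images come from elements $x_1,\dots,x_r\in E_n$. The group $\Gamma'$ acts trivially
on $\Zh(n)\cong\Zh$. By (M3), the étale class of $x_i$ restricts to the homomorphism
$\kappa_i=\xi_i\circ\rho\colon\Gamma'\to\Zh$. Since $E_n$ is free modulo torsion and
the $x_i$ are linearly independent, there are an integer $D\geq1$ and homomorphisms
$f_i\colon E_n\to\Z$ with $f_i(x_l)=D\delta_{il}$.

Suppose that $\sum_ia_i\kappa_i\equiv0\pmod m$ for integers $a_i$ and $m\geq1$. The
class of $x:=\sum_ia_ix_i$ in $H^1_{\text{\'et}}(F,\Z/m(n))$ then vanishes on
$\Gamma'$, so it is inflated from
\[
  H^1(\Gal(F\Qab/F),\Z/m(n)).
\]
The Galois group here is abelian, and central elements act trivially on group
cohomology. This cohomology group is therefore killed by $u^n-1$, and hence by $w$.
The injectivity in (M3) gives $wx\in mE_n$. Applying $f_i$, we see that $m$ divides
$wDa_i$. Thus every continuous character of $\Zh^r$ that vanishes on the image of
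$(\kappa_1,\dots,\kappa_r)$ is killed by $wD$. This image is closed, so it contains
$wD\Zh^r$.

Finally, $I$ is a $\Zh$-module that is stable under conjugation by $\rho(\gamma)$,
and this conjugation acts on $V_n(\A)$ by $u^n$. The operator
$\prod_{l\neq n}(\gamma-u^l)$ is the projection to $V_n(\A)$, multiplied by the
divisor $\prod_{l\neq n}(u^n-u^l)$ of $w^{h-1}$. So $I$ contains an open subgroup of
every $V_n(\A)$.
\end{proof}

\subsection{Density of \texorpdfstring{$\Sigma$}{Sigma}}

\begin{lemma}
\label{lem:step}
Let $N$ be a summand of a mixed Artin-Tate motive $N'$, and let $\sigma\in\Gamma$
satisfy $\rho_N(\sigma)\in\cG_N(\Q)$. Then there is $\sigma'\in\Gamma$ with
\[
  \rho_N(\sigma')=\rho_N(\sigma),\qquad
  \sigma'|_{F_{N'}}=\sigma|_{F_{N'}},\qquad
  \rho_{N'}(\sigma')\in\cG_{N'}(\Q).
\]
\end{lemma}

\begin{proof}
The surjection $\cG_{N'}\to\cG_N$ maps the unipotent radical $U_{N'}$ onto $U_N$.
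Hence
\[
  \cG_{N'}\to\cG_N\times_{\Gal(F_N/\Q)}\Gal(F_{N'}/\Q)
\]
is surjective, with a unipotent kernel $U\subseteq U_{N'}$. As $H^1(\Q,U)$ is trivial,
the rational point $(\rho_N(\sigma),\sigma|_{F_{N'}})$ lifts to some
$g\in\cG_{N'}(\Q)$. Then $g^{-1}\rho_{N'}(\sigma)\in U(\A)$.

The group $U(\Q)$ is dense in $U(\A)$. By Proposition~\ref{prop:open}, the image of
$\Gal(k/F_{N'}\Qab)$ meets $U(\A)$ in an open subgroup. So we can write
$g^{-1}\rho_{N'}(\sigma)=u\,\rho_{N'}(\tau)^{-1}$ with $u\in U(\Q)$, $\tau\in\Gamma$
and $\rho_{N'}(\tau)\in U(\A)$. The element $\sigma':=\sigma\tau$ has the required
properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Choose mixed Artin-Tate motives $N_0=0,N_1,N_2,\dots$, each a summand of the next,
such that every mixed Artin-Tate motive is a summand of one of them. Write $\rho_i$
and $F_i$ for $\rho_{N_i}$ and $F_{N_i}$. The fields $F_i$ exhaust $k$.

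Call a pair $(i,\sigma)$ with $\sigma\in\Gamma$ \emph{admissible} if $\rho_i(\sigma)$
is a rational point. It determines the non-empty compact set
\[
  C(i,\sigma):=\{\tau\in\Gamma:\rho_i(\tau)=\rho_i(\sigma)\},
\]
whose elements agree with $\sigma$ on $F_i$. For any $l>i$, Lemma~\ref{lem:step}
provides a \emph{refinement}: an admissible pair $(l,\sigma')$ with
$C(l,\sigma')\subseteq C(i,\sigma)$ and $\sigma'|_{F_l}=\sigma|_{F_l}$. For an infinite
sequence of refinements, the intersection of these compact sets is non-empty and
contained in $\Sigma$.

Every pair $(0,\sigma)$ is admissible, because $\rho_0=\chi$ is trivial on $\Gamma$.
Refining it first to level $l$, we find an element of $\Sigma$ that agrees with
$\sigma$ on $F_l$. Hence $\Sigma$ is dense.

Now let $L$ be as in the theorem, and let $(i,\sigma)$ be admissible. The group
$\rho_i(\Gamma)$ contains a compact subgroup of $U_{N_i}(\A)$ with finite index, so it
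is topologically finitely generated by Lemma~\ref{lem:nilpotent}. Consequently,
$\Gamma\to\Gal(L/\Qab)$ does not factor through it. Pick $\tau\in\Gamma\cap\ker\rho_i$
and $l>i$ such that $\tau$ acts non-trivially on $L\cap F_l$. Refine both $(i,\sigma)$
and $(i,\sigma\tau)$ to level $l$. This gives two admissible pairs whose compact sets
lie in $C(i,\sigma)$ and have disjoint images in $\Gal(L/\Qab)$. Repeating this step
produces an infinite binary tree, and its $2^{\aleph_0}$ branches give elements of
$\Sigma$ with distinct restrictions to $L$.
\end{proof}

\end{document}
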